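\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\xs}{x^\star}
\newcommand{\xh}{\hat x}
\newcommand{\cs}{c_\star}
\newcommand{\one}{\mathbf 1}

\title{Stochastic Bandits with Many Arms:\\ The Minimax Constant and a Brownian Search Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimax regret of the Gaussian bandit with $K$ arms and $n$ rounds, which has long been known to be of order $\sqrt{Kn}$. We prove that it equals $(\cs+o(1))\sqrt{Kn}$ whenever $K$ and $n/K$ tend to infinity, and we identify $\cs$ as the value of a search game played with stopping times of one Brownian motion. Analyzing the game, we obtain $0.905<\cs<0.995$. The first inequality shows that the classical hard instance, with one good arm among identical bad arms, is not least favorable.
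\end{abstract}

\section{Introduction}

The stochastic multi-armed bandit is the basic model of learning from data that the learner's own decisions generate. There are $K$ arms with unknown means $\theta\in[0,1]^K$. In each of $n$ rounds, a possibly randomized policy $\pi$ pulls an arm $A_t$ and observes an independent $\mathsf N(\theta_{A_t},1)$ reward. The worst-case difficulty of the problem is the \emph{minimax regret}
\[
R^\star(n,K)=\inf_\pi\ \sup_{\theta\in[0,1]^K}\ \EE\sum_{t=1}^n\Big(\max_i\theta_i-\theta_{A_t}\Big).
\]
Its order of growth goes back to \citet{auer02} and \citet{audibert09}. In the present model, for $n\ge K\ge2$, the standard bounds read
\begin{equation}\label{eq:known}
\tfrac1{27}\sqrt{(K-1)n}\le R^\star(n,K)\le 39\sqrt{Kn}+K
\end{equation}
\citep[Theorems 15.2 and 9.1]{lattimore20}. Neither constant in \eqref{eq:known} is sharp. For two arms, the search for the right constant began with \citet{vogel60}. For many arms, to our knowledge, it has not been known whether $R^\star(n,K)/\sqrt{Kn}$ converges at all. This paper answers that question.

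\begin{center}
\fbox{The ratio $R^\star(n,K)/\sqrt{Kn}$ converges, and its limit is the value of a Brownian search game.}
\end{center}

\subsection{Summary of Main Results}

Measure time in units of $n/K$ pulls and means in units of $\sqrt{K/n}$. Each arm then becomes a Brownian motion with drift. The hard instances turn out to have two parts: a \emph{background} of arms with drifts distributed according to some law $\nu$ on $(-\infty,0]$, and finitely many \emph{exceptional} arms with positive drifts $\bx=(x_1,\dots,x_k)$.

In the limiting game, the player knows $\nu$ but not $\bx$. She applies one stopping time to all arms. It must have finite mean on the background, and an exceptional arm is \emph{found} if the stopping time is infinite on its path. After seeing the drifts of the arms found, she may enlarge the stopping time and repeat. If she ends with the stopping time $\tau$, and $\xh$ is the best drift found (zero if there is none), then her loss is
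\begin{equation}\label{eq:loss}
\cL=\xs-\xh+\int(\xh-\mu)\,\EE_\mu[\tau]\,d\nu(\mu),\qquad \xs=\max_l x_l .
\end{equation}
The difference $\xs-\xh$ is the cost of missing the best arm, and the integral is the cost of the search. Define
\begin{equation}\label{eq:c}
\cs=\sup_{\nu}\ \sup_{\Pi}\ \inf_{\text{strategies}}\ \EE_{\bx\sim\Pi}[\cL],
\end{equation}
where $\nu$ and the prior $\Pi$ have finite support. Neither $K$ nor $n$ appears in this formula.

\begin{theorem}[Minimax constant; see Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:main}
As $K\to\infty$ and $n/K\to\infty$, at arbitrary relative speeds,
\[
R^\star(n,K)=\big(\cs+o(1)\big)\sqrt{Kn}.
\]
\end{theorem}

The game is simple enough that hand computation locates its value to within five percent.

\begin{theorem}[Size of the constant; see Theorem~\ref{thm:bounds}]\label{thm:size}
We have $0.905<\cs<0.995$.
\end{theorem}

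The lower estimate has a structural consequence. The usual minimax lower bounds plant one good arm among identical bad arms. In the game, the best such instance has value $0.9025\ldots$ (Remark~\ref{rem:needle}), so it is not least favorable. Nature does better by occasionally adding several decoys, which tempt the player to stop searching too soon.

The main difficulty in Theorem~\ref{thm:main} is the lower bound. A bandit policy may let its treatment of each arm depend on all other arms in an arbitrary way, so its aggregate behavior need not concentrate. We show that this behavior nevertheless lies close to a convex set generated by one-arm stopping times. This holds simultaneously for every sequence of discoveries that could have occurred.

Our results have limits. We do not have a closed form for $\cs$: the characterization \eqref{eq:c} is exact, but its numerical value is determined only to the accuracy of Theorem~\ref{thm:size}. We treat Gaussian rewards with known variance and known horizon. Finally, the optimal policy calls on a near-optimal strategy of the game, and we make no claim about its running time.

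\subsection{Related Work}

\paragraph{Minimax regret.}
\citet{auer02} proved the $\sqrt{Kn}$ lower bound, and \citet{audibert09} removed the logarithm from the upper bound. For rewards in $[0,1]$, \citet{zimmert19} obtained $\sqrt{2Kn}+O(K)$, even against an adversary. The two-armed constant was studied by \citet{vogel60} and \citet{bather83}, and computed numerically by \citet{kolnogorov11}. Diffusion limits with a fixed number of arms appear in \citet{kuang24} and \citet{adusumilli25}. Their dimension grows with $K$, and they do not address the limit $K\to\infty$.

\paragraph{Search and selection among many arms.}
\citet{posner66} and \citet{zigangirov66} studied the search for one drifting Brownian motion among many. Our stopping times are tests that may never terminate, as in \citet{robbins74}. For best-arm identification, \citet{kato25} expresses the minimax simple regret with fixed $K$ through Gaussian games. \citet{hassidim20} find a sample complexity for large $K$ that is sharp among elimination algorithms; we borrow their use of a random subsample as a reserve. \citet{li23} analyze greedy selection through boundary crossings of individual arms, a viewpoint related to Section~\ref{sec:bounds}. These selection problems do not charge for the quality of the arms sampled.

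\paragraph{Mean-field relaxations.}
Reducing many arms to one representative arm is classical for Bayesian problems with independent arms \citep{whittle88,weber90}. Here finitely many hidden arms determine the regret, so the limit remains a random game. To compare it with the bandit, we use the martingale dual of optimal stopping \citep{rogers02,haugh04}.

\subsection{Outline}
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:game} defines the game. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two halves of Theorem~\ref{thm:main}. Section~\ref{sec:bounds} proves Theorem~\ref{thm:size}. The appendices contain the proofs of several lemmas.

\section{Notation and Definitions}\label{sec:notation}

\paragraph{Rescaling.}
Put $m=n/K$, $\mu_i=\sqrt m\,\theta_i$, and $\mu^\star=\max_i\mu_i$. Let each pull last $1/m$ units of time, and divide the rewards by $\sqrt m$. The cumulative reward of arm $i$ is then a Brownian motion $B_i$ with drift $\mu_i$, observed at multiples of $1/m$. The total time is $K$. If arm $i$ receives time $T_i$, then the regret divided by $\sqrt{Kn}$ is the expectation of the \emph{cost}
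\[
\frac1K\sum_{i=1}^K(\mu^\star-\mu_i)T_i .
\]

\paragraph{Tests.}
Under $\PP_x$, let $B$ be a Brownian motion with drift $x$ started at zero, and let $U$ be an independent uniform variable. A \emph{test} is a $[0,\infty]$-valued stopping time $\tau=\tau(B,U)$ of the filtration $\sigma(U,B(s):s\le t)$. For $a>0$, the \emph{line test} $\tau_{a,\lambda}=\inf\{t:B(t)\le\lambda t-a\}$ satisfies the classical identities
\begin{equation}\label{eq:line}
\EE_\mu[\tau_{a,\lambda}]=\frac a{\lambda-\mu}\quad(\mu<\lambda),\qquad
\PP_x\{\tau_{a,\lambda}<\infty\}=e^{-2a(x-\lambda)_+}.
\end{equation}
The laws of $B|_{[0,L]}$ under $\PP_x$ and $\PP_y$ are at total variation distance at most
\begin{equation}\label{eq:tv}
|x-y|\sqrt L/2 .
\end{equation}

\section{The Search Game}\label{sec:game}

A \emph{background} is a finitely supported probability measure $\nu$ on $(-\infty,0]$. A \emph{configuration} is a nonempty finite list $\bx=(x_1,\dots,x_k)$ of positive numbers. A \emph{prior} is a finitely supported law $\Pi$ on configurations. A \emph{history} is a sequence $\omega=(f_1,\dots,f_{j-1})$ of finite, possibly empty, multisets of positive numbers. Histories form a tree rooted at the empty sequence, and $\omega^-$ denotes the parent of $\omega$.

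\begin{definition}[Strategy]
A \emph{strategy with $J$ stages} assigns to every history $\omega$ of length less than $J$ a test $\tau_\omega$, such that $\tau_\omega\ge\tau_{\omega^-}$ and $\int\EE_\mu[\tau_\omega]\,d\nu<\infty$.
\end{definition}

To play a strategy against $\bx$, draw independent pairs $(B_l,U_l)\sim\PP_{x_l}$. At stage $j$ the history is $\omega_j=(f_1,\dots,f_{j-1})$. Entry $l$ is \emph{found} at the first stage $j$ with $\tau_{\omega_j}(B_l,U_l)=\infty$, and $f_j$ is the multiset of values found at stage $j$. The loss is \eqref{eq:loss} with $\tau=\tau_{\omega_J}$, where $\xh$ is the largest value found, or zero if none is found. The loss is nonnegative. We write $V(\nu,\Pi)$ for the infimum of its expectation over all $J$ and all strategies, so that $\cs=\sup_{\nu,\Pi}V(\nu,\Pi)$. Section~\ref{sec:bounds}, which uses only the game, shows that $\cs$ is finite.

\begin{lemma}[Minimax strategies]\label{lem:minimax}
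Let $\nu$ be a background, $\cX$ a finite set of configurations, and $\varepsilon>0$. Some finite mixture of strategies has expected loss at most $\cs+\varepsilon$ against every $\bx\in\cX$.
\end{lemma}
\begin{proof}
The loss vectors of finite mixtures form a convex subset of $\mathbb R^{\cX}$. If it missed the orthant $(-\infty,\cs+\varepsilon)^{\cX}$, a separating hyperplane would give a prior with $V(\nu,\Pi)\ge\cs+\varepsilon$.
\end{proof}

The expected loss depends on a strategy through finitely many numbers. Fix $\Pi$, let $X$ be the set of values in its configurations, and let $M$ be their maximal length. Let $\cT_J$ be the finite tree of histories of length less than $J$ that contain at most $M$ values in total, all from $X$. The \emph{profile} of a strategy is the vector $v$ whose coordinates, for $\omega\in\cT_J$ and $x\in X$, are
\[
t_\omega=\int\EE_\mu[\tau_\omega]\,d\nu,\quad
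r_\omega=\int\mu\,\EE_\mu[\tau_\omega]\,d\nu,\quad
p_\omega(x)=\PP_x\{\tau_\omega=\infty\},\quad
q_\omega(x)=\PP_x\{\tau_\omega<\infty\}.
\]
An \emph{outcome} $o\in\{1,\dots,J,\infty\}^k$ lists the stage at which each entry of $\bx$ is found. It determines $\xh$ and the branch $\omega_1,\dots,\omega_J$. Since the entries are independent, the expected loss is the polynomial
\begin{equation}\label{eq:F}
F(v)=\sum_{\bx}\Pi(\bx)\sum_o\big(\xs-\xh+\xh\,t_{\omega_J}-r_{\omega_J}\big)
\prod_{j=1}^J\,\prod_{l:\,o_l=j}\big(p_{\omega_j}(x_l)-p_{\omega_{j-1}}(x_l)\big)\prod_{l:\,o_l=\infty}q_{\omega_J}(x_l),
\end{equation}
with the convention $p_{\omega_0}=0$.

\section{Attaining the Value of the Game}\label{sec:upper}

This section converts strategies of the game into bandit policies.

\begin{theorem}[Upper bound]\label{thm:upper}
There are absolute constants $C$ and $K_0$ such that, for all $n\ge K\ge K_0$,
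\[
R^\star(n,K)\le\big(\cs+CK^{-1/60}\big)\sqrt{Kn}+4K .
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:upper}}

Set $\varepsilon=K^{-1/60}$ and take $K$ large. All implied constants in this section are absolute.

We work in continuous time. A \emph{schedule} reveals, in finitely many adaptive moves, initial segments of at most $4K$ independent \emph{streams}. Each stream is a Brownian motion with the drift of some arm, and $T_i$ is the total length revealed from streams of arm $i$. A policy can execute a schedule exactly: whenever it runs out of a stream, it pulls the arm once and interpolates with an independent Brownian bridge. This wastes at most one pull per stream, and each pull has regret at most one. Stopping after $n$ pulls only lowers the regret. It therefore suffices to find a schedule of duration at least $K$ and expected cost at most $\cs+O(\varepsilon)$.

The drifts may range over all of $[0,\sqrt m]$. A short elimination phase, in the spirit of \citet{auer10}, narrows this range; see Appendix~\ref{app:upper}.

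\begin{lemma}[Range reduction]\label{lem:range}
There is a schedule with one stream per arm and expected cost $O(\varepsilon)$ that outputs a nonempty set $S$ of arms with
\[
\max_{i\in S}\mu_i\ge\mu^\star-2\xi,\qquad \min_{i\in S}\mu_i\ge\mu^\star-16\varepsilon^{-2}-4\xi,
\]
where $\xi\ge0$ is a random variable satisfying $\EE\xi^2\le K^{-2}$.
\end{lemma}

Run this schedule, and duplicate arms of $S$ until there are again $K$ arms. We will run a second schedule on these arms, with fresh streams, for time exactly $K$. The event $\{\xi>1\}$ and the loss $2\xi$ in the best drift contribute $O(\varepsilon)$ to its expected cost. We may thus assume that all drifts lie in an interval of length $D=20\varepsilon^{-2}$. The cost is then at most $D$, so events of probability $O(\varepsilon^3)$ contribute $O(\varepsilon)$.

Put $L=\varepsilon^{-6}$ and $h=\varepsilon^{13}$. Give each arm a \emph{coarse} stream of length $\varepsilon^{-3}$, a \emph{fine} stream of length $\varepsilon^{-27}$, and a \emph{main} stream. The estimates below are defined for all arms, but a stream is read only when the schedule needs it.

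\paragraph{Step 1 (Baseline).}
Let $\bar\mu_i$ be the empirical drift of the coarse stream. Sample $\lceil K\varepsilon^6\rceil$ arms uniformly with replacement, and call the one with the largest $\bar\mu_i$ the \emph{reserve}. Let $b$ be its estimate, and put $\cE=\{i:\bar\mu_i>b\}$. Outside an event of probability at most $2Ke^{-1/(2\varepsilon)}+e^{-1/\varepsilon}$, we have $|\bar\mu_i-\mu_i|\le\varepsilon$ for all $i$, and $|\cE|\le\varepsilon^{-7}$. From now on, measure all drifts relative to $b+\varepsilon$ by subtracting $(b+\varepsilon)t$ from the streams. Then
\begin{equation}\label{eq:base}
\mu_i\le0\ \text{ for } i\notin\cE,\qquad\text{and the reserve has drift in }[-2\varepsilon,0].
\end{equation}

\paragraph{Step 2 (Background).}
Let $\tilde\mu_i$ be the empirical drift of the fine stream, rounded to $h\mathbb Z$. Outside an event of probability at most $2Ke^{-1/(2\varepsilon)}$, we have $|\tilde\mu_i-\mu_i|\le2h$ for all $i$. Sample $N=\lceil\varepsilon^{-30}\rceil$ arms with replacement, and let $\nu$ be the empirical law of their values $\tilde\mu_i\wedge0$. Let $\nu_0$ be the empirical law of $\mu_i\wedge0$ over all $K$ arms.

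An empirical distribution function of $N$ samples has uniform error above $u$ with probability at most $2e^{-2Nu^2}$ \citep{massart90}. Taking $u=\varepsilon^{14}$, we find that with probability $1-O(\varepsilon^3)$ the Wasserstein-1 distance satisfies
\begin{equation}\label{eq:W1}
W_1(\nu,\nu_0)\le2h+D\varepsilon^{14}=O(\varepsilon^{12}).
\end{equation}

Let $\bx$ consist of the positive values $\tilde\mu_i$ with $i\in\cE$, together with one fictitious entry equal to $h$. Then $\mu^\star\le\xs+2h$. The schedule does not know $\bx$. It does know that $\bx$ lies in the finite set $\cX$ of configurations with at most $\varepsilon^{-7}+1$ entries from $h\mathbb Z\cap(0,D+1]$. It draws a strategy from the mixture that Lemma~\ref{lem:minimax} provides for $\nu$ and $\cX$.

\paragraph{Step 3 (Search).}
Give each arm its own uniform variable. At stage $j$, extend every main stream to time $\tau_{\omega_j}\wedge L$. When an arm reaches $L$, read its coarse stream; if it belongs to $\cE$, read its fine stream as well. If it turns out to be an entry of $\bx$, continue its path forever by simulation, with drift $\tilde\mu_i$. The path of the fictitious entry is simulated from the start.

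An entry with $\tau_{\omega_j}=\infty$ has necessarily reached $L$. Hence the schedule knows which entries are found at each stage, and reports them to the strategy. After the last stage, it plays the real arm found with the largest $\tilde\mu_i$, or the reserve if there is none. The whole schedule halts at time $K$, even if the stages are unfinished. On the exceptional events above, its behavior is arbitrary.

\paragraph{Step 4 (Cost).}
Condition on the coarse streams, the fine streams, and the two samples, outside the exceptional events. Then $\nu$ and $\bx$ are fixed. Let $\tau$ and $\xh$ be the final test and best value that the stages would produce if they were not halted. They do not depend on the main streams outside $\cE$. By \eqref{eq:tv}, the law of the outcome is within total variation $|\cE|h\sqrt L\le\varepsilon^3$ of its law in the game against $\bx$.

Since $\sum_iT_i=K$, the cost equals
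\[
\mu^\star-\xh+\frac1K\sum_i(\xh-\mu_i)T_i .
\]
We split the time into three parts.
\begin{itemize}
\item At most $K/L$ arms reach $L$ before the schedule halts. The coarse streams, the fine streams, and the search on $\cE$ therefore take time $O(K\varepsilon^3+\varepsilon^{-57})=O(K\varepsilon^3)$. They contribute $O(D\varepsilon^3)=O(\varepsilon)$.
\item The arm played after the search has drift at least $\xh-3\varepsilon$, so it contributes at most $3\varepsilon$.
\item For $i\notin\cE$, the coefficient $\xh-\mu_i$ is nonnegative by \eqref{eq:base}. Given the strategy and the outcome, the search on these arms contributes at most $\int g\,d\nu_0$ in expectation, where $g(\mu)=(\xh-\mu)\EE_\mu[\tau\wedge L]$.
\end{itemize}
By \eqref{eq:tv}, the function $g$ is Lipschitz on $[-D-1,0]$ with constant $O(DL^{3/2})=O(\varepsilon^{-11})$, whatever the test $\tau$. Thus \eqref{eq:W1} gives $\int g\,d\nu_0\le\int g\,d\nu+O(\varepsilon)$. The conditional expected cost is therefore at most $\min\{D,\cL+O(\varepsilon)\}$. Averaging over the strategy and the outcome gives $\cs+O(\varepsilon)$, as required. \qed

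\section{Asymptotic Optimality}\label{sec:lower}

We next show that no bandit policy can beat the game.

\begin{theorem}[Lower bound]\label{thm:lower}
For every background $\nu$ and prior $\Pi$,
\[
\liminf_{K\to\infty,\ n/K\to\infty}\frac{R^\star(n,K)}{\sqrt{Kn}}\ge V(\nu,\Pi).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $X$ and $M$ be as in Section~\ref{sec:game}. Put $\eta=\min X$, and now let $D$ be such that $X\cup\operatorname{supp}\nu\subset[-D,D]$. Generate an instance by drawing $\bx\sim\Pi$, planting its entries on distinct uniformly random arms, and drawing all other drifts independently from $\nu$. For large $m$, adding $D$ to all drifts places them in $[0,\sqrt m]$. This known shift does not affect the cost. It suffices to bound from below the expected cost of an arbitrary policy $\pi$ on this random instance.

Fix $L_0\ge1$ and an integer $J_0\ge M$. Put $J=J_0+M$, and let $L=\lceil L_0m\rceil/m$. Limits and $o(1)$ terms refer to $K,m\to\infty$ with $\nu,\Pi,L_0,J_0$ fixed. They are uniform in $\pi$.

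A \emph{staged policy} plays $J$ stages. Within a stage it pulls arms adaptively, but it never observes an arm beyond time $L$. At the end of each stage, the planted arms that have just reached $L$ are announced, together with their drifts. With $\xh$ the largest announced drift, or zero, its loss is
\begin{equation}\label{eq:Lambda}
\Lambda=\xs-\xh+\frac1K\sum_i(\xh-\mu_i)T_i .
\end{equation}
The first lemma says that delaying discoveries until the end of a stage costs little. It is proved in Appendix~\ref{app:stage}.

\begin{lemma}[Reduction to stages]\label{lem:stage}
There is a staged policy, whose stages each last at most $2K/J_0$ whatever is announced, such that $\EE\Lambda$ exceeds the expected cost of $\pi$ by at most $4DM/J_0$.
\end{lemma}

Fix this staged policy. Its total time is at most $4K$. By Wald's identity, conditionally on the drifts, replacing $\mu_iT_i$ by $B_i(T_i)$ in \eqref{eq:Lambda} does not change $\EE\Lambda$. We make this replacement.

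\paragraph{Change of measure.}
Let $\mathbb Q$ be the law under which all $K$ drifts are drawn independently from $\nu$. Under $\mathbb Q$, the processes $Z_i(t)=(t,B_i(t))$ are independent Markov chains on the time grid $\{0,1/m,\dots,L\}$. The likelihood ratio of an arm of drift $x$ to a background arm is
\[
\ell_x(t,b)=\frac{e^{xb-x^2t/2}}{\int e^{\mu b-\mu^2t/2}\,d\nu(\mu)} .
\]
Define the vector
\[
\varphi(t,b)=\Big(t,\ b,\ \big(\ell_x(t,b)\one_{\{t=L\}}\big)_{x\in X},\ \big(\ell_x(t,b)\one_{\{t<L\}}\big)_{x\in X}\Big).
\]
Bounding the denominator of $\ell_x$ below by one atom of $\nu$ shows that every moment of $Y_i=\max_{t\le L}\|\varphi(Z_i(t))\|$ is bounded under $\mathbb Q$, uniformly in $K$ and $m$.

Under $\mathbb Q$ nothing is planted, but we can feed the policy invented announcements. We do so along every branch of $\cT=\cT_J$, always with the same paths $B_i$. At the root, run the first stage. Suppose that the stage at $\omega$ has been run, and consider its child $(\omega,f)$, where $f=\{y_1,\dots,y_s\}$. Let
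\[
S_\omega(f)=\sum_{i_1,\dots,i_s}\ \prod_{a=1}^s\ell_{y_a}\big(Z_{i_a}(L)\big),
\]
where the sum is over tuples of distinct arms that reached $L$ during the stage at $\omega$. For $s=0$ the sum equals one. Draw a tuple with probability proportional to its summand, announce those arms with drifts $y_1,\dots,y_s$, and run the next stage. If there is no such tuple, make no further pulls on that subtree.

Let $T_{i\omega}$ be the time that arm $i$ has received by the end of the stage at $\omega$. The \emph{empirical profile} is
\[
\hat v=\Big(\frac1K\sum_{i=1}^K\varphi\big(Z_i(T_{i\omega})\big)\Big)_{\omega\in\cT}=\big(\hat t_\omega,\hat r_\omega,\hat p_\omega,\hat q_\omega\big)_{\omega\in\cT}.
\]
All its moments are bounded, and $\hat t_\omega\le4$.

\begin{lemma}[Loss of a staged policy]\label{lem:F}
We have $\EE\Lambda=\EE_{\mathbb Q}F(\hat v)+o(1)$.
\end{lemma}
\begin{proof}
Fix $\bx=(x_1,\dots,x_k)$, the planted positions $i_1,\dots,i_k$, and an outcome $o$. Together they prescribe all announcements. The outcome is $o$ exactly when, in the run with these prescribed announcements, each arm $i_l$ reaches $L$ at stage $o_l$, or never if $o_l=\infty$. The data of that run have density $\prod_l\ell_{x_l}(Z_{i_l}(T_{i_l}))$ with respect to $\mathbb Q$.

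Now sum over the positions, one stage at a time. The weighted sum over the arms announced at stage $j$ equals $S_{\omega_j}(f_j)$ times an expectation over the tuple drawn above. Consequently,
\[
\EE\big[\Lambda\one_{\{\text{outcome }o\}}\mid\bx\big]
=\frac{(K-k)!}{K!}\,\EE_{\mathbb Q}\Big[\big(\xs-\xh+\xh\,\hat t_{\omega_J}-\hat r_{\omega_J}\big)\,S_\infty\prod_{j=1}^JS_{\omega_j}(f_j)\Big].
\]
Here $S_\infty$ is the analogous sum for the entries with $o_l=\infty$. It runs over distinct arms that never reach $L$, evaluated at their final states.

Tuples with a repeated index make up a fraction $O(1/K)$ of all tuples in $\{1,\dots,K\}^s$. Hence, in every $L^p(\mathbb Q)$ with $p<\infty$,
\[
K^{-|f_j|}S_{\omega_j}(f_j)=\prod_{l:\,o_l=j}\big(\hat p_{\omega_j}(x_l)-\hat p_{\omega_{j-1}}(x_l)\big)+O(1/K).
\]
In the same way, $S_\infty$ gives the product of the $\hat q_{\omega_J}(x_l)$. Applying H\"older's inequality and summing over $o$ and $\bx$ yields \eqref{eq:F}.
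\end{proof}

\paragraph{Reduction to one arm.}
Consider families of tests $(\tau_\omega)_{\omega\in\cT}$ that take values in the time grid and satisfy $\tau_{\omega^-}\le\tau_\omega\le L$. Let $\cC$ be the set of all vectors $\big(\EE_{\mathbb Q}\,\varphi(Z(\tau_\omega))\big)_{\omega\in\cT}$ that they generate for a single arm. This set is bounded uniformly in $m$. It is convex because tests may use the variable $U$. The next lemma, proved in Appendix~\ref{app:feasible}, is the key step.

\begin{lemma}[Feasibility]\label{lem:feasible}
The distance from $\hat v$ to $\cC$ tends to zero in $\mathbb Q$-probability.
\end{lemma}

Since $F$ is a fixed polynomial and $\hat v$ has bounded moments, Lemmas~\ref{lem:F} and~\ref{lem:feasible} give
\begin{equation}\label{eq:infF}
\EE\Lambda\ge\inf\big\{F(v):v\in\cC,\ t_\omega\le5\text{ for all }\omega\big\}-o(1).
\end{equation}
Take any such $v$, with tests $\tau_\omega$. By Wald's identity and change of measure,
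\[
r_\omega=\int\mu\,\EE_\mu[\tau_\omega]\,d\nu,\qquad p_\omega(x)=\PP_x\{\tau_\omega=L\}=1-q_\omega(x).
\]
So $F(v)$ is the expected loss in a variant of the game where reaching $L$ counts as being found.

To obtain a true strategy, replace $\tau_\omega$ on the event $\{\tau_\omega=L\}$ by
\[
\rho=\inf\big\{t\ge L:\ B(t)-B(L)\le\eta(t-L)/2-\sqrt L\big\}.
\]
The tests remain nested. A background arm reaches $L$ with probability at most $5/L$, so by \eqref{eq:line} each $t_\omega$ grows by at most $10/(\eta\sqrt L)$. Also by \eqref{eq:line}, all entries have $\rho=\infty$ with probability at least $1-Me^{-\eta\sqrt L}$, and then the outcome is unchanged. The loss is always bounded by a constant depending only on $D$ and $\eta$. Therefore
\[
V(\nu,\Pi)\le F(v)+C_1L_0^{-1/2},
\]
where $C_1$ depends only on $\nu$ and $\Pi$.

By \eqref{eq:infF} and Lemma~\ref{lem:stage}, every policy has expected cost at least
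\[
V(\nu,\Pi)-C_1L_0^{-1/2}-4DM/J_0-o(1).
\]
Letting $K,m\to\infty$, and then $L_0,J_0\to\infty$, proves Theorem~\ref{thm:lower}. Together with Theorem~\ref{thm:upper}, it gives Theorem~\ref{thm:main}. \qed

\section{Bounds on the Constant}\label{sec:bounds}

We now estimate the value of the game.

\begin{theorem}[Value of the game]\label{thm:bounds}
The following hold.
\begin{enumerate}
\item[(i)] \textbf{(Decoys)} There is a prior $\Pi$ with $V(\delta_0,\Pi)>0.905$.
\item[(ii)] \textbf{(Line tests)} Every background and prior satisfy $V(\nu,\Pi)\le0.9946$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:bounds}(i)}

Take $\nu=\delta_0$. A test with $\EE_0\tau=t<\infty$ satisfies, by Jensen's inequality and Wald's identity,
\begin{equation}\label{eq:jensen}
\PP_x\{\tau<\infty\}=\EE_0\,e^{xB(\tau)-x^2\tau/2}\ge e^{-x^2t/2}.
\end{equation}

Consider an easier game. Entry $l$ rings and reveals its value at an independent exponential time $E_l$ of rate $x_l^2/2$. The player stops at a time $t\le1$ and loses $\xs-\xh(1-t)$, where $\xh$ is the largest value that has rung, or zero.

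This player can imitate any strategy. At history $\omega$, she waits until time $t_\omega$ and declares entry $l$ found if $e^{-x_l^2E_l/2}>q_\omega(x_l)$. By \eqref{eq:jensen}, such an entry has already rung. The variables $e^{-x_l^2E_l/2}$ are independent and uniform, so the outcomes have the correct probabilities. If some $t_\omega$ exceeds $1$, she stops at time $1$ and loses $\xs$, while the strategy loses at least $\xs$. Her loss is thus never larger than that of the strategy.

Give the configurations
\[
\bx^{(1)}=(1.6),\qquad \bx^{(2)}=(1.6,\,1.6,\,1.6,\,1.6,\,1.6,\,3)
\]
prior weights in the ratio $1:0.023$. Their total ringing rates are $1.28$ and $10.9$. The rule that stops at the first ring, or at time $1$, has expected losses
\[
1.25\,(1-e^{-1.28})>0.90245
\qquad\text{and}\qquad
3\kappa+1.4\cdot\frac{6.4}{10.9}\,(1-\kappa)>1.0218,
\]
where $\kappa=(1-e^{-10.9})/10.9$.

We claim that this rule is Bayes optimal. Stopping before the first ring loses $\xs$, which is never better. Waiting after a first ring of value $3$ cannot help either. Suppose that, after a first ring of value $1.6$ at time $u$, the player waits a further time $d(u)$ if nothing else rings. Set $d(u)=0$ if she has stopped before $u$. Against $\bx^{(1)}$, the wait adds
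\[
1.6\int_0^1 1.28\,e^{-1.28u}\,d(u)\,du
\]
to the loss. Against $\bx^{(2)}$, it helps only if a second ring occurs during the wait. This has probability at most $9.62\,d(u)$ and saves at most $1.4$. The total saving is therefore at most
\[
1.4\cdot9.62\int_0^1 6.4\,e^{-10.9u}\,d(u)\,du .
\]
Since $0.023\cdot1.4\cdot9.62\cdot6.4<1.6\cdot1.28$, the claim follows. Hence
\[
V(\delta_0,\Pi)\ge\frac{0.90245+0.023\cdot1.0218}{1.023}>0.905 .\tag*{\qed}
\]

\begin{remark}[One good arm]\label{rem:needle}
The line tests $\tau_{a,x/2}$ attain equality in \eqref{eq:jensen}. Increasing $a$ in small steps shows that the single configuration $(x)$ with background $\delta_0$ has value exactly $2(1-e^{-x^2/2})/x$. The maximum over $x$ is $0.9025\ldots<\cs$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:bounds}(ii)}

For $\lambda>\max\operatorname{supp}\nu$, define the harmonic mean
\[
H(\lambda)=\Big(\int\frac{d\nu(\mu)}{\lambda-\mu}\Big)^{-1}.
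\]
It tends to zero at the left endpoint, and $H'\ge1$ by the Cauchy--Schwarz inequality. Put $z_0=1/\sqrt3$ and choose $\lambda_0$ with $H(\lambda_0)=z_0$. Call $z=\lambda-\lambda_0+z_0$ the \emph{level} of a slope or drift $\lambda$. Then $H(\lambda)\ge z$ for $z\ge z_0$.

At level $z\ge z_0$, use the line test with slope $\lambda$ and depth
\[
a(z)=\frac1{3\min\{z,1\}} .
\]
These tests increase as $z$ decreases. By \eqref{eq:line}, the background time at level $z$ is $t=a(z)/H(\lambda)$. It satisfies $t\le s(z):=a(z)/z$, and $t=s=1$ at $z_0$.

Let $x$ be the level of $\xs$, and $y$ the level of the current $\xh$. The strategy starts above all values in the prior and lowers $z$ until $y\ge\max\{z,0.99\}$ or $z=z_0$. Since $\int(\lambda-\mu)\EE_\mu[\tau]\,d\nu=a(z)$, its loss on stopping is
\begin{equation}\label{eq:lineloss}
x-y+a(z)+(y-z)t\ \le\ xs+(1-s)(x-y),\qquad s=s(z).
\end{equation}
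The right side no longer involves $\nu$. It is continuous in $z$ and nonincreasing in $y$. We may therefore lower $z$ continuously, since finite grids of levels attain the resulting bound up to an arbitrarily small error.

If $x<0.99$, the search ends at $z_0$ and the loss is at most $x$. Suppose that $x\ge0.99$, so that finding a best entry stops the search. Fix one best entry and parametrize the search by $s$. By \eqref{eq:line}, this entry is still unfound at $s$ with probability
\[
q(s)=e^{-2a(z)(x-z)_+}.
\]
Condition on all other entries. Let $z_1$ be the level at which the search would stop without the chosen entry, and put $u=s(z_1)$. By \eqref{eq:lineloss}, the conditional expected loss is at most
\begin{equation}\label{eq:R}
x\int_0^uq(s)\,ds+q(u)(1-u)\big(x-\max\{z_1,0.99\}\big).
\end{equation}
We bound this in three cases, using the notation
\[
I(w)=\int_0^w\frac23e^{-2\delta/3}\frac{\delta}{1+w-\delta}\,d\delta,\qquad
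G(x)=x\int_{1/3}^1e^{2/3-2x\sqrt{s/3}}\,ds .
\]

\paragraph{Case 1 ($0.99\le x<1$).}
Here $q(3/4)=e^{-(x-2/3)}<3/4$, so \eqref{eq:R} is at most $15/16+0.01$.

\paragraph{Case 2 ($x\ge z_1\ge1$).}
Put $w=x-z_1$. The depth is $1/3$ throughout the search. The chosen entry is found at level $x-\delta$ if $\delta<w$, where $\delta$ is exponential with rate $2/3$. In that event, \eqref{eq:lineloss} gives a loss of at most $\frac13+\frac{\delta}{3(x-\delta)}$. Otherwise it gives at most $\frac13+w$. Since $x\ge1+w$, the quantity \eqref{eq:R} is at most
\begin{equation}\label{eq:case2}
\tfrac13+we^{-2w/3}+\tfrac13I(w),
\end{equation}
with equality when $z_1=1$.

\paragraph{Case 3 ($x\ge1\ge z_1$).}
Now $u\in[1/3,1]$ and $q(u)=e^{2/3-2x\sqrt{u/3}}$. Replace the maximum in \eqref{eq:R} by $0.99$, and call the resulting upper bound $\Psi(u)$. Then
\[
\Psi'(u)=q(u)\Big(0.99-\frac{(1-u)\,x\,(x-0.99)}{\sqrt{3u}}\Big).
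\]
The bracket increases with $u$, so $\Psi$ is largest at an endpoint. With $w=x-1$, the equality case of \eqref{eq:case2} gives
\begin{equation}\label{eq:ends}
\Psi(\tfrac13)=\tfrac13+\big(w+\tfrac1{150}\big)e^{-2w/3}+\tfrac13I(w),\qquad
\Psi(1)=\tfrac13\big(1+we^{-2w/3}+I(w)\big)+G(1+w).
\end{equation}
The first expression also dominates \eqref{eq:case2}. The following estimate, verified in Appendix~\ref{app:calculus}, finishes the proof.

\begin{lemma}[Two scalar inequalities]\label{lem:calculus}
Both expressions in \eqref{eq:ends} are at most $0.9946$ for all $w\ge0$.
\end{lemma}

\appendix

\section{Proof Deferred from Section~\ref{sec:upper}}\label{app:upper}

We prove Lemma~\ref{lem:range}. Let $k_0=\lceil\log_2(1/\varepsilon)\rceil$, and choose $k_1\ge k_0$ with $4^{k_1}\ge\sqrt m$. For $k=k_1,k_1-1,\dots,k_0$, extend the stream of each surviving arm to time $8^{-k}$. Then discard every arm whose empirical drift is more than $2\cdot4^k$ below the largest one. Let $S$ be the set of arms that survive all rounds.

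Let $e_k=\max_{i\le K}|8^kB_i(8^{-k})-\mu_i|$, and put $\xi=\sum_{k\ge k_0}(e_k-4^k)_+$. A standard normal variable $\zeta$ satisfies $\EE(|\zeta|-u)_+^2\le e^{-u^2/2}$ for $u\ge0$. Hence, for large $K$,
\[
(\EE\xi^2)^{1/2}\le\sum_{k\ge k_0}\big(K8^ke^{-2^{k-1}}\big)^{1/2}\le K^{-1}.
\]

If the best surviving arm is discarded in round $k$, then the drift of the empirical leader is smaller by at most $2(e_k-4^k)_+$. So the best surviving drift is always at least $\mu^\star-2\xi$. An arm that survives round $k$ therefore has gap at most
\[
2\xi+2\cdot4^k+2e_k\le4^{k+1}+4\xi .
\]
Taking $k=k_0$ gives the claims about $S$. Every arm entering round $k$ has gap at most $4^{k+2}+4\xi$; for $k=k_1$ this holds by the choice of $k_1$. The expected cost is thus at most $\sum_{k\ge k_0}8^{-k}(4^{k+2}+4\EE\xi)=O(\varepsilon)$. \qed

\section{Proofs Deferred from Section~\ref{sec:lower}}

\subsection{Proof of Lemma~\ref{lem:stage}}\label{app:stage}

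Let $T_i$ be the times used by $\pi$, and let $\xh$ be the largest drift of a planted arm with $T_i\ge L$, or zero. Every arm with $T_i>L$ has $\mu_i\le\xh$. Since $\sum_iT_i=K$, the cost of $\pi$ is at least
\[
\Lambda_0=\xs-\xh+\frac1K\sum_i(\xh-\mu_i)(T_i\wedge L).
\]

The staged policy emulates $\pi$ with a fixed random seed, and stores all observations for reuse. When $\pi$ asks for an observation of arm $i$ beyond time $L$, the policy generates it artificially. If the arm has been announced, it uses the announced drift. Otherwise it uses a drift drawn once from the posterior of $\nu$ given $B_i|_{[0,L]}$.

Each stage emulates $\lceil n/J_0\rceil$ further rounds of $\pi$, stopping at round $n$. If the stage ends with no new announcement, it is accepted. Otherwise it is rejected: the artificial observations of the newly announced arms are erased, and $\pi$ is rewound to the start of the stage. At most $M$ stages are rejected, so $J$ stages suffice. Each lasts at most $2K/J_0$ when $n\ge J_0$.

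A planted arm is announced at the end of the stage in which it reaches $L$. Observations generated for it with a wrong drift are therefore used only in a rejected stage. Hence the accepted stages form a run of $\pi$ on the following paths: each true path on $[0,L]$, continued with the true drift for a planted arm and with a posterior draw for a background arm.

These paths have the original joint law with the planted positions and values. So $(\xs,\xh,(T_i\wedge L)_i)$ has its original law in the emulated run. Moreover, $T_i\wedge L$ does not depend on the continuation of path $i$, so each pair $(\mu_i,T_i\wedge L)$ has its original law too. It follows that $\EE\Lambda_0$ is the same in both experiments.

It remains to compare $\Lambda$ with $\Lambda_0$. The largest announced drift is at least the $\xh$ of the emulated run. Increasing $\xh$ does not increase $\Lambda_0$, because $\sum_i(T_i\wedge L)\le K$. The real observation times exceed the times $T_i\wedge L$ only through rejected stages, hence by at most $2MK/J_0$ in total. Each extra unit of time adds at most $2D/K$. Thus $\Lambda\le\Lambda_0+4DM/J_0$. \qed

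\subsection{Proof of Lemma~\ref{lem:feasible}}\label{app:feasible}

All expectations are under $\mathbb Q$. Fix a vector $w=(w_\omega)_{\omega\in\cT}$ with $\|w\|\le1$, and consider a single arm with natural filtration $(\cF_t)$.

Working from the leaves of $\cT$ to the root, let $G_\omega$ be the value function of the optimal stopping problem for the chain $Z$ with horizon $L$ and payoff
\[
\langle w_\omega,\varphi\rangle+\sum_{\omega'\text{ child of }\omega}G_{\omega'} .
\]
Then $G_\omega$ dominates this payoff, and $G_\omega(Z(t))$ is a supermartingale. Let $\tau_\omega$ be the first time from $\tau_{\omega^-}$ onward at which $G_\omega$ equals its payoff, starting from zero at the root. Optional stopping gives
\begin{equation}\label{eq:support}
G_{\rm root}(0,0)=\sum_\omega\big\langle w_\omega,\EE\,\varphi(Z(\tau_\omega))\big\rangle\le\sup_{v\in\cC}\langle w,v\rangle .
\end{equation}

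Write the Doob decomposition $G_\omega(Z(t))=G_\omega(0,0)+N_\omega(t)-A(t)$, where $N_\omega$ is a martingale and $A$ is predictable and nondecreasing. By induction on the tree, $|G_\omega(Z(t))|\le|\cT|\,\EE[Y\mid\cF_t]$. Hence $\EE[A(L)-A(t)\mid\cF_t]\le2|\cT|\,\EE[Y\mid\cF_t]$, and
\[
\EE A(L)^2\le2\,\EE\sum_{t<L}\big(A(L)-A(t)\big)\big(A(t+\tfrac1m)-A(t)\big)\le4|\cT|\,\EE[YA(L)].
\]
By the Cauchy--Schwarz inequality, $\EE N_\omega(L)^2\le C_2$ for a constant $C_2$ independent of $K$, $m$, and $w$.

Return to the $K$ arms, and let $N_{i\omega}$ be this martingale for arm $i$. Set $T_{i\omega^-}=0$ at the root. On every path,
\[
\big\langle w_\omega,\varphi(Z_i(T_{i\omega}))\big\rangle+\sum_{\omega'\text{ child of }\omega}G_{\omega'}\big(Z_i(T_{i\omega})\big)
\le G_\omega\big(Z_i(T_{i\omega^-})\big)+N_{i\omega}(T_{i\omega})-N_{i\omega}(T_{i\omega^-}).
\]
Sum over $\omega$, so that the value functions telescope, and average over $i$. With \eqref{eq:support}, this yields
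\begin{equation}\label{eq:dual}
\langle w,\hat v\rangle-\sup_{v\in\cC}\langle w,v\rangle\le\frac1K\sum_{\omega\in\cT}\Delta_\omega,\qquad
\Delta_\omega=\sum_{i=1}^K\big(N_{i\omega}(T_{i\omega})-N_{i\omega}(T_{i\omega^-})\big).
\end{equation}

Along the branch leading to $\omega$, each pull is determined by earlier observations on that branch and by independent randomness. The same is true of the invented announcements. Thus $\Delta_\omega$ is a sum of martingale differences, one per pull, and each increment of each $N_{i\omega}$ is used at most once. Therefore $\EE\Delta_\omega^2\le KC_2$, and the right side of \eqref{eq:dual} tends to zero in probability.

Since $\cC$ is convex, the distance from $\hat v$ to $\cC$ is the supremum of the left side of \eqref{eq:dual} over $\|w\|\le1$. That expression is Lipschitz in $w$, with a constant that is bounded in probability, and the dimension of $w$ is fixed. Applying \eqref{eq:dual} on an arbitrarily fine finite net proves the lemma. \qed

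\section{Proof Deferred from Section~\ref{sec:bounds}}\label{app:calculus}

We prove Lemma~\ref{lem:calculus}. First,
\[
\frac1{1+v}\le\frac17+\frac67e^{-2v/3}\qquad\text{for }v\ge0 .
\]
Indeed, this says that $(6-v)e^{2v/3}/(1+v)\le6$, which is clear for $v\ge6$. The function equals $6$ at zero. Its only interior local maximum on $[0,6]$ is at $v=(5+\sqrt7)/2$, where it is less than $5.8$. Substituting $v=w-\delta$ and integrating gives
\begin{equation}\label{eq:I}
\frac13I(w)\le\frac1{14}+e^{-2w/3}\,\frac{2w^2-w-1.5}{21}.
\end{equation}

By \eqref{eq:I}, the first expression in \eqref{eq:ends} is at most
\[
\frac{17}{42}+e^{-2w/3}\,\frac{2w^2+20w-1.36}{21}.
\]
This is largest at the positive root $w=1.7848\ldots$ of $w^2+7w=15.68$, where it equals $0.99455\ldots$.

The second expression is at most
\[
f(w)=\frac{17}{42}+g(w)+G(1+w),\qquad g(w)=e^{-2w/3}\,\frac{2w^2+6w-1.5}{21}.
\]
Direct integration gives
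\[
G(x)=\frac1x\Big[\big(x+\tfrac32\big)e^{-2(x-1)/3}-\big(\sqrt3\,x+\tfrac32\big)e^{-2(\sqrt3x-1)/3}\Big].
\]
By its definition, $G$ is also a mixture, of total mass $\frac23e^{2/3}$, of the functions $xe^{-\beta x}$ with $\beta\in[2/3,2/\sqrt3]$. Each of these decreases for $x\ge3/2$ and has second derivative at most $\beta e^{-3}$. So $G$ decreases on $[3/2,\infty)$, and $G''<0.075$.

The function $g$ is largest at $w=\sqrt{21}/2$, where it is less than $0.236$. Also $G(2.4)<0.352$. Hence $f(w)<0.993$ for $w\ge1.4$.

For $0\le w\le1.4$, we have
\[
g''(w)=\frac{e^{-2w/3}}{21}\Big(\frac89w^2-\frac83w-\frac{14}3\Big)\le-\frac29e^{-14/15}<-0.087,
\]
so $f$ is concave on this interval. To four decimal places,
\[
f(0.8)=0.9830,\qquad f(0.9)=0.9836,\qquad f(1)=0.9820 .
\]
The maximum thus lies in $[0.8,1]$. Extending the two chords through $w=0.9$ bounds it by $0.986$. \qed

\end{document}
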